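\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem*{thmm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{gl}}
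\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\rb}{\overline\rho}
\newcommand{\la}{\mathrm{la}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\eo}{e_{\mathrm{ord}}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cork}{cork}

\begin{document}

\title{Local indecomposability of almost all ordinary Galois representations in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenberg's conjecture predicts that the Galois representation of an ordinary modular form without complex multiplication does not split at $p$. We prove its analogue in arbitrary rank for almost all forms. Consider the forms on a unitary group of signature $(1,n-1)$ which have a fixed weight, are ordinary at one of at least two places above $p$, and lift a fixed generic residual representation with large image. In level $p^r$, all but a proportion $O(p^{-r})$ of them are maximally non-split at that place. The proof shows that a split family produces coherent cohomology classes of singular weight, and more of them than limit multiplicities allow.
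\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a $p$-ordinary newform of weight at least two. On a decomposition group at $p$, its Galois representation is an extension of one character by another. Adibhatla and Manoharmayum \cite{AM} showed, for Hilbert modular forms satisfying a large image hypothesis and some local conditions, that this extension splits modulo $p^m$ exactly when $f$ has a companion form modulo $p^m$. Behind their theorem lies the conjecture of Greenberg and Coleman that only CM forms are split modulo every power of $p$.

Weight two is treated in \cite{Hi2,Zh}, and certain residually dihedral forms in \cite{CWE}. In general weight the basic result is that of Ghate and Vatsal \cite{GV}, extended to Hilbert modular forms in \cite{BGV}: under residual hypotheses, a Hida family without CM is generically non-split, so that the conjecture holds for almost all its members. Beyond rank two there are results of Deo and Palvannan \cite{DP} on certain Siegel families, under pseudo-nullity hypotheses. In this paper we prove a theorem of Ghate--Vatsal type in every rank.

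Let $F=F^+F_0$, with $F^+$ totally real and $F_0$ an imaginary quadratic field in which $p$ splits. Fix an isomorphism $\mathbb C\cong C:=\mathbb C_p$ and an embedding $\sigma:F\to C$. Let $v$ and $u$ be the places of $F$ and $F_0$ induced by $\sigma$. Take a hermitian space over $F$ of dimension $n\geq 2$, of signature $(1,n-1)$ at $\sigma$ and $(0,n)$ at the other embeddings inducing $u$, and let $G$ be its similitude group. Then
\[
G(\Q_p)=\Q_p^\times\times GL_n(F_v)\times G',\qquad G'=\prod_{w\mid u,\ w\neq v}GL_n(F_w).
\]
Fix a neat tame level $K^p$. Let $K_v(r)\subset GL_n(\CO_v)$ consist of the matrices which are upper unipotent modulo $p^r$, let $K'_r\subset G'$ be the principal congruence subgroup of level $p^r$, and put
\[
K(r)=K^p\times\Z_p^\times\times K_v(r)\times K'_r .
\]
The Shimura varieties $X_K$ of $G$ have dimension $n-1$ and are defined over $F$.

By a \emph{weight} we mean an irreducible algebraic representation $\xi$ of $G$ over $\overline\Q_p$ which is trivial on the factor $\Q_p^\times$. A \emph{form} of weight $\xi$ is an irreducible $G(\mathbb A_f)$-constituent $\pi$ of $\varinjlim_K H^{n-1}(X_K,\xi^\vee)$ having vectors fixed by some $K(r)$. Base change \cite{Sh} attaches to $\pi$ a representation $\rho_\pi:G_F\to GL_n(\overline\Q_p)$. We normalise it so that the characteristic polynomials of Frobenius are the Hecke polynomials of $X_K$. If $\pi$ is ordinary at $v$, then $\rho_\pi|_{G_v}$ preserves a full flag
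\[
\rho_\pi=\Fil^1\supset\Fil^2\supset\dots\supset\Fil^{n+1}=0
\]
ordered by Hodge--Tate weights. We say that $\pi$ \emph{splits at $i$} if $\Fil^i/\Fil^{i+2}$ is a sum of two characters on an open subgroup of inertia. We call $\pi$ \emph{uniserial} if it splits at none of $i=1,\dots,n-1$. In that case the $\Fil^j$ are the only subspaces stable under inertia, so $\rho_\pi|_{G_v}$ is indecomposable in the strongest sense.

\begin{thmm}
Let $\rb:G_F\to GL_n(\overline{\mathbb F}_p)$ be a continuous representation, and make the following assumptions.
\begin{itemize}
\item Global conditions.
\begin{enumerate}
\item[(GC1)] The representation $\mathrm{ad}^0\rb$ is irreducible.
\item[(GC2)] There is a prime $\ell\neq p$, split completely in $F$ and at which $K^p$ is hyperspecial, such that for all $w\mid\ell$ the eigenvalues $\alpha_j$ of $\rb(\mathrm{Frob}_w)$ satisfy $\alpha_j\neq\ell\alpha_k$ for $j\neq k$.
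\end{enumerate}
\item Local conditions.
\begin{enumerate}
\item[(LC1)] The field $F^+$ has at least two places above $p$.
\item[(LC2)] Some form which is ordinary at $v$ has residual representation $\rb$.
\end{enumerate}
\end{itemize}
Fix any weight $\xi$. Let $d(r)$ be the dimension of the $v$-ordinary part of $H^{n-1}(X_{K(r)},\xi^\vee)$ belonging to $\rb$, and let $d^{\mathrm{sp}}(r)$ be the contribution to $d(r)$ of the forms which are not uniserial. Then $d(r)\to\infty$ and
\[
d^{\mathrm{sp}}(r)/d(r)=O(p^{-r}).
\]
\end{thmm}

There is no condition on the field $F_v$ or on the ramification of the forms away from $p$, and $\rb|_{G_v}$ may be trivial. It follows that uniserial forms are Zariski dense in every component of the $v$-ordinary Hecke algebra (Corollary \ref{dense}). We do not prove Greenberg's conjecture for an individual form of weight greater than two.

Ghate and Vatsal specialise a split family to weight one, where the companion forms glue to a classical form, and then use the finiteness of the Galois image. When $n\geq 3$ one can still make two Hodge--Tate weights collide, but the resulting representations have infinite image. We replace finiteness by a count. Theorem \ref{bound} bounds the failure of the Sen operator to be regular in such a weight by the coherent cohomology of one automorphic bundle. The bundle has singular infinitesimal character, so its cohomology grows more slowly than the volume as the level in $G'$ increases. A positive proportion of split forms would make it grow like the volume.

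The link between the Sen operator and classicality in singular weight is due to Pan \cite{Pa} for modular curves, and was established for $GSp_4$ in weight two by Boxer, Calegari, Gee and Pilloni \cite{BCGP}. Our proof of Theorem \ref{bound} rests on the geometric Sen theory of Rodr\'iguez Camargo \cite{RC1,RC2} and on the translation principle of Beilinson and Bernstein \cite{BB}, which has been applied to these sheaves in \cite{QS,LP}. It identifies the Sen operator with the natural endomorphism of a translation functor, familiar from \cite{CR}, and needs neither higher Coleman theory nor multiplicity one. The use of limit multiplicities to control ranks over Iwasawa algebras comes from Calegari and Emerton \cite{CE}.

\section{Toolkit}

The hypotheses of the Main Theorem are in force from now on. In particular $F^+\neq\Q$, so the $X_K$ are projective. Coefficients lie in a finite extension $E\subset C$ of $\Q_p$, which we enlarge when necessary. The cyclotomic character is $\chi$, and its Sen weight is $1$.

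Let $B=TN$ be the upper triangular subgroup of $GL_n(F_v)$. Write $T_0$ and $N_0$ for the groups of integral points, and $T_r\subset T_0$ for the congruence subgroup of level $p^r$. Put $\Gamma_r=T_r\times K'_r$. The group $\Gamma_2$ is uniform, and $\Gamma_r=\Gamma_2^{p^{r-2}}$.

\subsection{Coranks}
Let $Y$ be an admissible Banach representation of a uniform group. Its \emph{corank} $\cork Y$ is the rank of its dual over the Iwasawa algebra, which is a Noetherian domain.

\begin{lem}\label{corank}
Let $Y$ be an admissible Banach representation of $\Gamma_2$. For a character $\kappa$ of $T_2$, regard the eigenspace $Y[\kappa]$ as a representation of $K'_2$.
\begin{enumerate}
\item[(a)] For a finite-dimensional continuous representation $W$ of $\Gamma_2$,
\[
\dim\Hom_{\Gamma_r}(W,Y)=[\Gamma_2:\Gamma_r]\,\bigl(\dim W\cdot\cork Y+O(p^{-r})\bigr).
\]
The same holds with $K'_r$ in place of $\Gamma_r$.
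\item[(b)] If $\cork Y>0$, then $\cork Y[\kappa]>0$ for every $\kappa$.
\item[(c)] If $\cork Y=0$, there is a non-zero $D\in\CO_E[[T_2]]$ such that $\cork Y[\kappa]=0$ whenever $D(\kappa)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
For trivial $W$, part (a) is a theorem of Harris \cite{Ha}; see also \cite{CE}. In general apply it to $W^*\otimes Y$. A finite free resolution of the dual of $Y$ shows that this has corank $\dim W\cdot\cork Y$.

Write $\Lambda=\CO_E[[\Gamma_2]]=\CO_E[[K'_2]][[x_1,\dots,x_m]]$, where the central variables $x_j$ generate the ideal of $\kappa$. Let $M$ be a finitely generated $\Lambda$-lattice in the dual of $Y$. If $M$ has positive rank, it has a non-zero map to $\Lambda$. After dividing by a power of $x_1$, we get a non-zero map to $\Lambda/x_1$. Repeating this gives a non-zero map $M/(x_1,\dots,x_m)\to\CO_E[[K'_2]]$, which proves (b).

If $M$ is torsion, each of its finitely many generators is killed by a non-zero element of $\Lambda$. Expand these elements as power series in coordinates on $K'_2$ with coefficients in $\CO_E[[T_2]]$. For (c), take $D$ to be the product of one non-zero coefficient from each.
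\end{proof}

\subsection{Ordinary cohomology and its Galois action}
Let $\fm$ be the maximal ideal attached to $\rb$ in the Hecke algebra at the good primes split in $F_0$. By (GC2), the mod $p$ cohomology of every $X_{K^pK_p}$, localised at $\fm$, lies in degree $n-1$ (\cite{CS}, \cite[Theorem 1.4]{Ko}). In a Galois cover of such varieties, the localised integral cohomology is therefore projective over the group ring. It follows that the completed cohomology $\widetilde H^j_\fm$ of \cite{Em} vanishes for $j\neq n-1$, and that $\widetilde H:=\widetilde H^{n-1}_\fm$ is a direct summand of a finite sum of copies of $\mathcal C(K_p,E)$.

Choose a uniformiser $\varpi$ of $F_v$ and put $t=\diag(\varpi^{n-1},\dots,\varpi,1)$. The operator $U=\sum_{x\in N_0/tN_0t^{-1}}xt$ acts on $N_0$-invariants. Set
\[
\BS=\eo\widetilde H^{\,\Z_p^\times\times N_0},\qquad \eo=\lim_m U^{m!}.
\]
We use two standard consequences of Hida's independence of level and of weight (see \cite{Hi1}) together with the projectivity above. First, $\BS\cong\mathcal C(\Gamma_2,E)^{\oplus m}$ as a representation of $\Gamma_2$, and $m>0$ by (LC2). Second, for $r\geq2$,
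\begin{equation}\label{control}
\eo H^{n-1}(X_{K(r)},\xi^\vee)_\fm=\Hom_{\Gamma_r}(\xi^N,\BS),
\end{equation}
compatibly with the Galois and Hecke actions. Hence
\begin{equation}\label{total}
d(r)=m\cdot\dim\xi^N\cdot[\Gamma_2:\Gamma_r].
\end{equation}

Let $\widetilde F$ be the Galois closure of $F$.

\begin{lem}\label{typic}
Let $\pi$ be a form with residual representation $\rb$, and let $H_\pi$ be its contribution to $H^{n-1}(X_K,\xi^\vee)$. As a representation of $G_{\widetilde F}$, the space $H_\pi$ is a direct sum of copies of $\rho_\pi$.
\end{lem}

\begin{proof}
We follow the method of \cite{FN}. The Lie algebra of the projective image of $\rho_\pi$ is non-zero, because the Hodge--Tate weights are distinct. It spans a subrepresentation of $\mathrm{ad}^0\rho_\pi$, which is irreducible by (GC1). So the Zariski closure $L$ of $\rho_\pi(G_{\widetilde F})$ contains $SL_n$.

Let $\mathcal G$ be the Zariski closure of the image of $G_{\widetilde F}$ in $GL(H_\pi)\times L$. At good primes split completely in $F$, Frobenius satisfies the Hecke polynomial on $H_\pi$ (\cite{We}; see also \cite{EG}). By Chebotarev's theorem, for every $(g_1,g_2)\in\mathcal G$ the characteristic polynomial of $g_2$ kills $g_1$. Thus the kernel $\mathcal U$ of $\mathcal G\to L$ is unipotent, and $\mathcal G=\mathcal U\rtimes L$.

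Let $S$ be the diagonal subgroup of $L$. On each connected component of $S$, a weight of $S$ in $H_\pi$ agrees with one of the $n$ diagonal entries. These entries are distinct characters of the identity component, so the same entry serves on every component. Hence $H_\pi|_L$ is a sum of standard representations. It follows that $\mathrm{Lie}\,\mathcal U\subset\mathrm{End}(H_\pi)$ is a sum of trivial and adjoint representations. If it were non-zero, it would contain an $S$-fixed element $x\neq0$. For $s\in S$ with distinct entries, $s\exp(x)$ would then act non-semisimply on $H_\pi$ while being killed by a separable polynomial. So $\mathcal U=1$.
\end{proof}

Normalise the Artin map so that uniformisers correspond to geometric Frobenius elements. Fix an open subgroup $\CI$ of the inertia group at $v$ with $\CI\subset G_{\widetilde F}$ and $\Art^{-1}(\CI)\subset 1+p^2\CO_v$. For $\tau\in\CI$ and $1\leq j\leq n$ define
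\[
\Psi_j(\tau)=\chi(\tau)^{j-n}\,[\diag(1,\dots,\Art^{-1}\tau,\dots,1)]^{-1}\in\CO_E[T_2],
\]
with $\Art^{-1}\tau$ in position $j$. Write $\psi_j^\kappa$ for the specialisation of $\Psi_j$ at a character $\kappa$ of $T_2$.

Suppose that a $v$-ordinary form $\pi$ contributes through \eqref{control} to $\BS[\kappa]$. Then $\kappa$ is the highest weight of $\xi$ at $v$ times a character of finite order; we call such characters \emph{classical}. By local--global compatibility, $\CI$ acts on $\gr^j\rho_\pi$ through $\psi_j^\kappa$ (see \cite{Ca} and \cite[Theorem 2.4]{Th}, whose proof is local at $v$).

\begin{lem}\label{flag}
Let $\kappa$ be any character of $T_2$. Every finite-dimensional $\CI$-stable subspace $H\subset\BS[\kappa]$ has an $\CI$-stable filtration $H=\Fil^1\supset\dots\supset\Fil^{n+1}=0$ such that $\CI$ acts on $\gr^j$ through $\psi_j^\kappa$.
\end{lem}

\begin{proof}
For $\tau_1,\dots,\tau_n\in\CI$, the operator $(\tau_n-\Psi_n(\tau_n))\cdots(\tau_1-\Psi_1(\tau_1))$ kills each $\BS^{\Gamma_r}$, by \eqref{control} and Lemma \ref{typic}. The union of these spaces is dense, so it kills $\BS$. Now set $\Fil^{j+1}=\sum_{\tau}(\tau-\psi_j^\kappa(\tau))\Fil^j$.
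\end{proof}

\subsection{Geometric Sen theory}
Let $\fg$ be the Lie algebra of $G$ over $E$. Let $\fg_v$ be the part coming from $GL_n(F_v)$, and $\gl_n\subset\fg_v$ the factor indexed by $\sigma$, with matrix units $e_{ab}$. Let $V$ be the standard representation of this factor, with basis $\bv_1,\dots,\bv_n$ and weights $\delta_1,\dots,\delta_n$. For an integral weight $\nu$ of $\fg_v$ with $\sigma$-component $(\nu_1,\dots,\nu_n)$, let $M(\nu)$ be the Verma module, $L(\nu)$ its simple quotient, and
\[
a_j(\nu)=\nu_j-j+1 .
\]

Let $\CX$ be the Shimura variety over $C$ of tame level $K^p$ and infinite level at $p$. Its Hodge--Tate period map takes values in the space $\BP$ of lines in $V$, with tautological sequence
\[
0\to\CL\to V\otimes\CO\to\CQ\to0 .
\]
Let $\fp^0\subset\CO\otimes\gl_n$ be the stabiliser of $\CL$, and $\fn^0=\mathcal Hom(\CQ,\CL)$ its nilpotent radical. Let $\theta$ be the invariant section of $\fp^0/\fn^0$ which is $1$ on $\CL$ and $0$ on $\CQ$.

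Write $\CO^\la$ for the sheaf of locally analytic vectors in the completed structure sheaf of $\CX$. An equivariant bundle $\CV$ on $\BP$ pulls back to a pro-\'etale bundle $\widehat\CV$ on $\CX$, and we put $\CV^\la=\CV\otimes_{\CO_\BP}\CO^\la$. Call $\CV$ \emph{semisimple} if $\fn^0$ kills it. It then comes from a representation of the Levi subgroup, and $\widehat\CV$ is the pull-back of the corresponding automorphic bundle $\CV^\aut$ on $X_K$ \cite{CS}. We use the following results of Rodr\'iguez Camargo.
\begin{enumerate}
\item[(S1)] Over small affinoids of $X_K$, and hence globally, the derived locally analytic vectors in the pro-\'etale cohomology of $\widehat\CV$ on $\CX$ are computed by $\CV^\la$. Moreover $H^j(\CX,\CO^\la)=(\widetilde H^j\widehat\otimes C)^\la$. For $\CV=\CO$ this is \cite[Theorem 1.1.8]{RC2} and its proof. It extends to semisimple $\CV$ because $\CV^\aut$ is locally free, and then to all $\CV$ by d\'evissage.
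\item[(S2)] The sheaf $\CO^\la$ is killed by $\fn^0$ \cite[Theorem 1.1.9]{RC2}. So $\theta$ acts on $\CV^\la$ when $\CV$ is semisimple. This action is $\CO_\BP$-linear and commutes with $G(\Q_p)$ and the Hecke operators.
\item[(S3)] On the $\Z_p^\times$-invariants of $(\widetilde H^j\widehat\otimes C)^\la$, the Sen operator of the Galois action at the embedding $\sigma$ is $-\theta$ \cite[Theorem 1.1.10]{RC2}.
\item[(S4)] Let $W$ be an algebraic representation of $G$ and let $\CV$ be semisimple. The $q$-th direct image of $W\otimes\widehat\CV$ from the pro-\'etale to the \'etale site of $X_{K,C}$ is $(H^q(\fn^0,W)\otimes\CV)^\aut$ (\cite[Theorem 1.0.3]{RC1} and \cite[Theorem 1.1.4]{RC2}).
\end{enumerate}

Put $\Theta=\theta-(n-1)$. Let $P(x)$ be the polynomial over the centre of the enveloping algebra of $\gl_n$ which specialises on each $M(\nu)$ to $\prod_j(x-a_j(\nu))$. On a tensor product of two $\gl_n$-modules put $\Omega=\sum_{a,b}e_{ab}\otimes e_{ba}$.

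\begin{lem}\label{theta}
Let $\CM=\CV^\la$ with $\CV$ semisimple.
\begin{enumerate}
\item[(a)] We have $P(\Theta)=0$ on $\CM$.
\item[(b)] The operator $\Omega$ on $V\otimes\CM$ agrees with $1\otimes\Theta$ on the subsheaf $\CL\otimes\CM$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\fn^0$ kills $\CM$, the centre acts through its Harish-Chandra projection to the centre of the enveloping algebra of $\fp^0/\fn^0$. So (a) is an identity in the latter, and it can be checked at the point $\langle\bv_n\rangle\in\BP$ on the $\fn^0$-coinvariants of all Verma modules. There the highest weight vector of $M(\nu)$ survives, and $\Theta=e_{nn}-n+1$ acts on it by $a_n(\nu)$. This proves (a).

For (b), let $y_a$ be the coordinates on $V$ and let $\phi$ be a linear form. Put $x_a=y_a/\phi$, so that $\sum_a\bv_a\otimes x_a$ generates $\CL$ where $\phi\neq0$. For a local section $m$ of $\CM$,
\[
\Omega\Bigl(\sum_b\bv_b\otimes x_bm\Bigr)=\sum_a\bv_a\otimes\Bigl(\sum_bx_be_{ba}m+\sum_b(e_{ba}x_b)m\Bigr).
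\]
The endomorphism $\sum_bx_be_{ba}$ of $V\otimes\CO$ has image in $\CL$ and acts on $\CL$ by $x_a$. It is therefore $x_a\theta$ modulo $\fn^0$. On functions $e_{ba}$ acts by $-y_a\,\partial/\partial y_b$, so $\sum_be_{ba}x_b=-(n-1)x_a$. The right-hand side is thus $\sum_a\bv_a\otimes x_a\Theta m$.
\end{proof}

\subsection{Locally analytic coefficients}\label{coefficients}
Let $I\subset GL_n(F_v)$ be the upper Iwahori subgroup. Fix a character $\eta$ of $T_0$ of finite order, and extend it to $B$ trivially on $N$ and on diagonal matrices of powers of $\varpi$. For a $\fg_v$-module $M$ in the BGG category with integral weights, put
\[
\CA(M)=\Hom_{\fg_v,B}\bigl(M\otimes\eta,\ \mathcal C^\la(IB,E)\bigr),
\]
where $\fg_v$ and $B$ act by right translation. The monoid generated by $I$ and $t$ acts on $\CA(M)$ by left translation. The contravariant functor $\CA$ is exact, being the part supported on $IB$ of the functor of Orlik and Strauch \cite{OS,Br}.

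The space $\CA(M(\nu))$ consists of the locally analytic functions on the lower unipotent part $\overline N_1$ of $I$, with
\begin{equation}\label{taction}
(t\phi)(x)=\nu(t)^{-1}\phi(t^{-1}xt).
\end{equation}
It is the union of the Banach spaces $\CA^s_\nu$ of $s$-analytic functions. For large $s$ the unit ball of $\CA_\nu^s$ is stable under $I$ and under $\nu(t)t$, and $t$ acts compactly.

Fix a compact open subgroup $K'\subset G'$, put $K_p=\Z_p^\times\times I\times K'$, and define
\[
\BK(M,\CV)=R\Gamma\bigl(K_p,\ \CA(M)\otimes R\Gamma(\CX,\widehat\CV)\bigr)=R\Gamma\bigl(K_p,\ \CA(M)\otimes R\Gamma(\CX,\CV^\la)\bigr).
\]
Tensor products and cohomology are taken in solid vector spaces, after which we keep only the underlying bounded complex of $C$-vector spaces. The equality follows from (S1) and two facts recalled in \cite[\S2.1]{RC1}. These are the projection formula for locally analytic vectors, and the description of group cohomology as the invariants in the Lie algebra cohomology of derived locally analytic vectors.

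The functor $\BK$ takes short exact sequences in either variable to triangles. It carries commuting actions of $[K_ptK_p]$, of the tame Hecke operators and, for semisimple $\CV$, of $\Theta$. By Wigner's lemma, the centre of the enveloping algebra acts on $H^*\BK(M,\CV)$ in the same way through $M$ as through $\CV^\la$.

\begin{lem}\label{wigner}
\begin{enumerate}
\item[(a)] For semisimple $\CV$, the operator $\prod_j(\Theta-a_j(\nu))$ kills $H^*\BK(M(\nu),\CV)$.
\item[(b)] There is a natural isomorphism $\BK(M,V\otimes\CV)\cong\BK(V^*\otimes M,\CV)$. On cohomology it carries the operator $\Omega$ of $V\otimes\CV^\la$ to the operator $-\Omega-n$ of $V^*\otimes M$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Lemma \ref{theta}(a). The isomorphism in (b) is the tensor identity $\CA(V^*\otimes M)=V\otimes\CA(M)$. Let $z=\sum e_{ab}e_{ba}$ be the Casimir element, which acts by $n$ on $V$ and on $V^*$. With subscripts showing where an operator acts,
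\[
z_{V\otimes\CV}=z_\CV+n+2\Omega_{V,\CV},\qquad z_{V^*\otimes M}=z_M+n+2\Omega_{V^*,M}.
\]
On cohomology $z_{V\otimes\CV}=z_M$ and $z_{V^*\otimes M}=z_\CV$. Adding the two equations gives (b).
\end{proof}

\section{Splitting in singular weight}

Fix $i$ with $1\leq i\leq n-1$. Let $\beta=\delta_i-\delta_{i+1}$, a simple root of $\fg_v$, and let $s_\beta$ be its reflection. Choose an integral weight $\mu$ with
\[
\langle\mu,\beta^\vee\rangle=0,\qquad\langle\mu,\beta'^\vee\rangle=n\ \text{ for all other simple roots $\beta'$ of $\fg_v$,}
\]
and put $\lambda=\mu+\delta_{i+1}$. Then
\[
h:=a_i(\lambda)=a_{i+1}(\lambda),
\]
and any other two of the $a_j(\lambda)$ differ by at least $n+1$. Note that $s_\beta\cdot\mu=\lambda-\delta_i$. For $n=2$ and $F_v=\Q_p$, the weights $\mu$ and $\lambda$ are the classical weights two and one.

\subsection{The Sen operator and coherent cohomology}
For $0\leq q\leq n-1$ put $\CE_q=H^q(\fn^0,L(\mu)^*)$. By Kostant's theorem this is an irreducible semisimple bundle, on which $\theta$ acts by $-\mu_{n-q}-q$. Define
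\[
\CW=(\CE_{n-i-1}\otimes\CL^{-1})^\aut .
\]
Let $X(c,K')$ be the Shimura variety over $C$ whose level at $p$ is the product of $\Z_p^\times$, the principal congruence subgroup of level $\varpi^c$, and $K'$.

\begin{lem}\label{limit}
For fixed $c$, we have $\dim H^*(X(c,K'_r),\CW)=o([K'_2:K'_r])$ as $r\to\infty$.
\end{lem}

\begin{proof}
The $\CE_q^\aut$ are the bundles of the dual BGG complex of $L(\mu)^*$. The automorphic representations contributing to their cohomology have infinitesimal character $\{a_j(\mu)\}$ at $\sigma$. Since $\theta=-1$ on $\CL^{-1}$, tensoring $\CE_q$ with $\CL^{-1}$ raises the entry $a_{n-q}$ by one. So the infinitesimal character of $\CW$ at $\sigma$ is $\{a_j(\lambda)\}$, which is singular.

Over $\mathbb C$, the varieties are compact ball quotients. The dimension of $H^*(\CW)$ on a component is a fixed linear combination of the multiplicities of the finitely many unitary representations with this infinitesimal character. None of them is in the discrete series. Above a component of $X(c,K'_2)$, the components of $X(c,K'_r)$ are all isomorphic, and they correspond to a decreasing sequence of normal subgroups of a cocompact lattice. By (LC1) these subgroups have trivial intersection. In such a tower, the multiplicity of a representation outside the discrete series is $o(\text{volume})$ by \cite{DW}.
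\end{proof}

\begin{thm}\label{bound}
Let $\eta$ be a character of $T_0$ of conductor dividing $\varpi^c$, with $c\geq1$. Let $K'\subset G'$ be compact open, and put $H=\BS[\lambda\eta]^{K'}$. Let $\CN$ be the restriction of $\Theta-h$ to the generalised $h$-eigenspace of $\Theta$ in $H\otimes_EC$. Then $\CN^2=0$ and
\[
\dim(\ker\CN/\im\CN)\leq\dim H^*(X(c,K'),\CW).
\]
\end{thm}

\begin{proof}
On all the complexes $\BK(M,\CV)$ we write $U=\lambda(t)[K_ptK_p]$. Only finitely many maximal ideals of the tame Hecke algebra occur in completed cohomology. Choose an integral Hecke operator $R$ which lies outside $\fm$ and inside all the others. Let $f$ be the characteristic polynomial of $RU$ on the finite-dimensional space $H$; its roots are units. Put
\[
\BK^\circ=\mathrm{fibre}\bigl(\BK\to\BK[1/f(RU)]\bigr).
\]
This operation preserves triangles, and it kills $\BK$ when $f(RU)$ is invertible. A subscript $h-1$ will denote localisation at the prime $(\Theta-h+1)$ of $C[\Theta]$.

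\medskip\noindent\emph{Step 1: the cohomology of $\BK^\circ(M(\lambda),\CO)$ is $H\otimes C$ in degree $n-1$, and it injects into that of $\BK(M(\lambda),\CO)$.}

The cohomology of $\BK(M(\lambda),\CO)$ is computed by a Hochschild--Serre spectral sequence with terms
\[
\varinjlim_sH^a\bigl(K_p,\CA^s_\lambda\widehat\otimes\widetilde H^j_{\fm'}\widehat\otimes C\bigr).
\]
If $\fm'\neq\fm$, then $RU$ is locally nilpotent on the cohomology of the natural lattice modulo $p$, so $f(RU)$ is invertible.

If $\fm'=\fm$, only $(a,j)=(0,n-1)$ contributes, because $\widetilde H$ is a summand of a sum of copies of $\mathcal C(K_p,E)$. For the same reason, evaluation at $1$ embeds $(\CA^s_\lambda\widehat\otimes\widetilde H)^{K_p}$ as a dense subspace of $\widetilde H^{\Z_p^\times\times N_0\times K'}[\lambda\eta]$. This embedding respects $U$, and on the source $RU$ is compact of norm at most one. The source is therefore the sum of a finite-dimensional ordinary part and a part on which $RU$ is topologically nilpotent. The ordinary part is dense in $H$, hence equal to $H$. On the other part $f(RU)$ is invertible.

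This proves the claim. It also shows that $H$ consists of locally analytic vectors, and the identification respects $\Theta$.

\medskip\noindent\emph{Step 2: translation away from the wall.}

Consider the exact sequence
\[
0\to\CO\to V\otimes\CL^{-1}\to\CQ\otimes\CL^{-1}\to0 .
\]
On locally analytic sections, the operator $1\otimes\Theta$ of the middle term induces $\Theta-1$ on the left and $\Theta$ on the right. Apply $\BK(M(\lambda),-)$ and localise at the value $h-1$ of this operator. As $h-1$ is not among the $a_j(\lambda)$, the right-hand term vanishes by Lemma \ref{wigner}(a). So the generalised $h$-eigenspace of $\Theta$ in $H^*\BK(M(\lambda),\CO)$ is
\[
H^*\BK(V^*\otimes M(\lambda),\CL^{-1})_{h-1}.
\]
By Lemmas \ref{theta}(b) and \ref{wigner}(b), the operator $\Theta-1$ on the former is induced by the endomorphism $\Omega'=-\Omega-n$ of $V^*\otimes M(\lambda)$.

Let $m_\lambda$ be the highest weight vector of $M(\lambda)$ and put $w_k=\bv_k^*\otimes m_\lambda$. Let $F_k$ be the submodule generated by $w_k,\dots,w_n$, so that $F_k/F_{k+1}=M(\lambda-\delta_k)$. We have
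\[
\Omega w_k=-\sum_{b\geq k}\bv_b^*\otimes e_{bk}m_\lambda,\qquad \bv_b^*\otimes e_{bk}m_\lambda=e_{bk}w_b+w_k\quad(b>k).
\]
Therefore
\begin{equation}\label{omega}
\Omega'w_k=(a_k(\lambda)-1)w_k+\sum_{b>k}e_{bk}w_b .
\end{equation}
For $k\neq i,i+1$ no $a_j(\lambda-\delta_k)$ equals $h-1$. By Lemma \ref{wigner}(a) we may then replace $V^*\otimes M(\lambda)$ by $\CP=F_i/F_{i+2}$, which is an extension
\begin{equation}\label{extension}
0\to M(\mu)\to\CP\to M(s_\beta\cdot\mu)\to0 .
\end{equation}
By \eqref{omega}, the endomorphism $\Omega'-(h-1)$ of $\CP$ kills $w_{i+1}$ and sends $w_i$ to $e_{i+1,i}w_{i+1}$. It is thus the composite
\begin{equation}\label{composite}
\CP\to M(s_\beta\cdot\mu)\to M(\mu)\to\CP ,
\end{equation}
in which the middle arrow is the standard embedding of Verma modules.

Combining this with Step 1, we find that $\BK^\circ(\CP,\CL^{-1})_{h-1}$ has cohomology only in degree $n-1$. This cohomology is the space on which $\CN$ acts, and $\CN$ is induced by \eqref{composite}.

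\medskip\noindent\emph{Step 3: $\BK^\circ(M(w\cdot\mu),\CL^{-1})=0$ for all $w\neq1,s_\beta$ in the Weyl group of $\fg_v$.}

Put $\nu=w\cdot\mu$, and normalise valuations so that $\varpi$ has valuation one. Some simple reflection $s_{\beta'}\neq s_\beta$ lies below $w$ in the Bruhat order. Hence $\mu-\nu$ is $(n+1)\beta'$ plus a sum of positive roots, and $(\lambda-\nu)(t)$ has valuation at least $n+1$.

The pull-back of $\CL^{-1}$ has an $\widehat\CO^+$-lattice generated by the images of the $\bv_a^*$. It is stable under $K_p$, under the tame Hecke correspondences and under $\sigma(\varpi)^{n-1}t$. Tensoring it with the unit ball of $\CA^s_\nu$ and taking cohomology gives a derived $p$-complete complex. By \eqref{taction}, $U$ acts on this complex as $(\lambda-\nu)(t)\sigma(\varpi)^{1-n}$ times an integral endomorphism. This scalar has positive valuation and $f(0)$ is a unit, so $f(RU)$ is invertible. Now invert $p$ and pass to the limit over $s$.

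\medskip\noindent\emph{Step 4: $\dim H^*\BK^\circ(L(\mu),\CL^{-1})_{h-1}\leq\dim H^*(X(c,K'),\CW)$.}

We have $\CA(L(\mu))=L(\mu)^*\otimes A$, where $A$ is the space of locally constant functions on $\overline N_1$. For $b\geq c$ let $A_b\subset A$ be the subspace of functions which are constant modulo $\varpi^b$. It is stable under $I$ and $t$, and $tA_{b+1}\subset A_b$. So in forming $\BK^\circ$ we may replace $A$ by $A_c$. Now $A_c$ is a summand of the regular representation of the quotient of $I$ by the principal congruence subgroup of level $\varpi^c$. It therefore suffices to bound the generalised $(h-1)$-eigenspace of $\Theta$ in the pro-\'etale cohomology of $L(\mu)^*\otimes\widehat\CL^{-1}$ on $X(c,K')$.

Put $\CM=(\CL^{-1})^\la$ and $\fg^0=\CO^\la\otimes\fg$. By (S1), the cohomology over a small affinoid consists of the invariants of the level subgroup in $H^*(\fg,L(\mu)^*\otimes\CM)$. The Hochschild--Serre spectral sequence for the ideal $\fn^0$ of the Lie algebroid $\fg^0$ has terms
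\[
E_2^{a,q}=H^a(\fg^0/\fn^0,\ \CE_q\otimes\CM).
\]
The section $\theta$ of $\fg^0/\fn^0$ commutes with $\fg$. By Cartan's formula, its diagonal action on $\CE_q\otimes\CM$ induces zero on these terms. So the operator $\Theta$ of $\CM$ acts on row $q$ by
\[
\mu_{n-q}+q-(n-1)=a_{n-q}(\mu).
\]
These scalars are distinct, so the spectral sequence degenerates and splits. In particular the term $E_2^{0,q}$ gives a direct summand $(\CE_q\otimes\CL^{-1})^\aut$ of the $q$-th direct image. By (S4) the direct image is a vector bundle of the same rank, so the summand is all of it. Thus $\Theta$ acts on the $q$-th direct image by $a_{n-q}(\mu)$. This equals $h-1$ only for $q=n-i-1$, where the direct image is $\CW$. The Leray spectral sequence gives the claim.

\medskip\noindent\emph{Step 5: the count.}

Let $H^j$, $S^j$, $Q^j$, $Z^j$ be the cohomology groups of $\BK^\circ(M,\CL^{-1})_{h-1}$ for $M=\CP$, $M(\mu)$, $M(s_\beta\cdot\mu)$, $L(\mu)$ respectively. Put $z_j=\dim Z^j$. From \eqref{extension}, and from the BGG resolution of $L(\mu)$ together with Step 3, we get long exact sequences
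\[
\cdots\to Q^j\xrightarrow{b}H^j\xrightarrow{a}S^j\to Q^{j+1}\to\cdots,\qquad
\cdots\to Z^j\to S^j\xrightarrow{\partial}Q^j\to Z^{j+1}\to\cdots .
\]
By Step 2, $H^j=0$ for $j\neq n-1$, and $\CN=b\partial a$ on $H^{n-1}$.

For $j<n-1$ the sequences give $\dim S^j\leq z_j+\dim S^{j-1}$. For $j>n-1$ they give $\dim Q^j\leq z_{j+1}+\dim Q^{j+1}$. The complexes are bounded, so
\[
\dim S^{n-2}\leq\sum_{j\leq n-2}z_j,\qquad\dim Q^{n}\leq\sum_{j\geq n+1}z_j .
\]
In degree $n-1$ we have $\im\CN\subset\im b=\ker a\subset\ker\CN$, so $\CN^2=0$. Moreover
\begin{align*}
\dim(\ker\CN/\ker a)&\leq\dim\ker\partial+\dim\ker b\leq z_{n-1}+\dim S^{n-2},\\
\dim(\im b/\im\CN)&\leq\dim\coker\partial+\dim\coker a\leq z_n+\dim Q^{n}.
\end{align*}
Hence $\dim(\ker\CN/\im\CN)\leq\sum_jz_j$, and Step 4 finishes the proof.
\end{proof}

\subsection{The split subspace and proof of the Main Theorem}
Choose a finite order character $\eta_0$ of $T_2$ such that, for $\kappa_0=\lambda\eta_0$, the characters $\psi_i^{\kappa_0}$ and $\psi_{i+1}^{\kappa_0}$ of $\CI$ are different. The Sen weight of $\psi_j^{\kappa_0}$ at $\sigma$ is $-a_j(\lambda)-(n-1)$, so the ratio of any other pair of these characters has infinite order.

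We claim that there is $\gamma\in\CI$ such that the $n$ numbers $\psi_j^\kappa(\gamma)$ are distinct for $\kappa=\kappa_0$ and for every classical $\kappa$. The condition $\psi_i^{\kappa_0}(\gamma)\neq\psi_{i+1}^{\kappa_0}(\gamma)$ defines a non-empty open set. The remaining conditions remove the kernels of countably many characters of infinite order, and these have measure zero.

Fix such a $\gamma$. Put $\Pi=\prod_{j\neq i+1}(\gamma-\Psi_j(\gamma))$ and
\[
Y_i=\{x\in\BS:\ \gamma x=\Psi_i(\gamma)x,\ \text{ and }\ \Pi\tau x=0\text{ for all }\tau\in\CI\}.
\]
This is a closed subspace of $\BS$, stable under $T_0\times G'$, and so an admissible representation of $\Gamma_2$.

To interpret it, let $\kappa$ be $\kappa_0$ or classical, and let $H\subset\BS[\kappa]$ be as in Lemma \ref{flag}. Then $H$ is the sum of the eigenspaces $H_j$ of $\gamma$ for the eigenvalues $\psi_j^\kappa(\gamma)$, and $\Fil^j=\bigoplus_{k\geq j}H_k$. The operator $\Pi$ is a non-zero multiple of the projection onto $H_{i+1}$. Therefore
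\begin{equation}\label{meaning}
Y_i\cap H=\{x\in H_i:\ \tau x\equiv\psi_i^\kappa(\tau)x \bmod \Fil^{i+2}\ \text{ for all }\tau\in\CI\}.
\end{equation}

\begin{thm}\label{torsion}
The representation $Y_i$ has corank zero.
\end{thm}

\begin{proof}
Let $\eta$ be one of the finitely many extensions of $\eta_0$ to $T_0$, and let $\varpi^c$ be a multiple of all their conductors. Put $H=\BS[\lambda\eta]^{K'_r}$, filtered as in Lemma \ref{flag}.

By (S3), the Sen operator of $H$ is $-\Theta-(n-1)$. The Sen operator depends only on the action of $\CI$ and is functorial in it. So $\Theta$ preserves the filtration on $H\otimes C$ and acts on $\gr^j$ by $a_j(\lambda)$. Its generalised $h$-eigenspace is thus identified with $(\Fil^i/\Fil^{i+2})\otimes C$, and
\[
\im\CN\subset\gr^{i+1}\otimes\, C .
\]
By \eqref{meaning}, the subspace $(Y_i\cap H)\oplus\gr^{i+1}$ of $\Fil^i/\Fil^{i+2}$ is a direct sum of characters of $\CI$, so $\CN$ kills it. Theorem \ref{bound} and Lemma \ref{limit} now give
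\[
\dim(Y_i\cap H)\leq\dim(\ker\CN/\im\CN)\leq\dim H^*(X(c,K'_r),\CW)=o([K'_2:K'_r]).
\]
Summing over $\eta$ and using Lemma \ref{corank}(a), we find that $Y_i[\kappa_0]$ has corank zero over $K'_2$. By Lemma \ref{corank}(b), $Y_i$ has corank zero.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Carry out the construction above for each $i$. Over $\overline\Q_p$, decompose the space \eqref{control} according to the form $\pi$ and the character $\kappa$ of $T_2$. By Lemma \ref{typic}, each piece is a sum of copies of $\rho_\pi|_\CI$.

Suppose that $\pi$ splits at $i$. In characteristic zero, an extension which splits on a subgroup of finite index is split, so $\Fil^i/\Fil^{i+2}$ splits on $\CI$. The splitting must be given by the eigenline of $\gamma$ with eigenvalue $\psi_i^\kappa(\gamma)$. By \eqref{meaning}, one $n$-th of the piece then lies in $\Hom_{\Gamma_r}(\xi^N,Y_i)$. Hence
\[
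d^{\mathrm{sp}}(r)\leq n\sum_{i=1}^{n-1}\dim\Hom_{\Gamma_r}(\xi^N,Y_i)=O\bigl(p^{-r}[\Gamma_2:\Gamma_r]\bigr),
\]
by Theorem \ref{torsion} and Lemma \ref{corank}(a). Comparison with \eqref{total} completes the proof.
\end{proof}

\section{Families and Greenberg's conjecture}

\subsection{Two consequences}
Let $\mathbb T$ be the closure of the integral tame Hecke algebra acting on $\BS$. Its spectrum is the space of $p$-adic eigensystems lifting $\rb$ which are ordinary at $v$ and unrestricted at the other places above $u$. The first consequence is the form that the theorem of Ghate and Vatsal takes here.

\begin{cor}\label{dense}
For any weight $\xi$, the uniserial forms of weight $\xi$ are Zariski dense in $\mathrm{Spec}\,\mathbb T$. In particular they are dense in each irreducible component.
\end{cor}

\begin{proof}
Let $a\in\mathbb T$ vanish at all these forms, and let $Y$ be its kernel on $\BS$. Then $\dim\Hom_{\Gamma_r}(\xi^N,Y)\geq d(r)-d^{\mathrm{sp}}(r)$, so $Y$ has the same corank as $\BS$. The dual of $\BS/Y$ is thus a torsion submodule of a free module. Hence $Y=\BS$ and $a=0$.
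\end{proof}

The second allows the level at $v$ to stay fixed.

\begin{cor}
There is a non-zero $D\in\CO_E[[T_2]]$ with the following property. Let $\xi$ be a weight, and let $\kappa$ be the product of its highest weight at $v$ and a finite order character of $T_0$. Suppose that $\BS[\kappa]\neq0$ and $D(\kappa)\neq0$. Then the forms which are not uniserial contribute a proportion $O(p^{-r})$ of $\Hom_{K'_r}(\xi^N,\BS[\kappa])$.
\end{cor}

\begin{proof}
Take the product of the elements given by Lemma \ref{corank}(c) for $Y_1,\dots,Y_{n-1}$. Each $Y_i[\kappa]$ then has corank zero, while $\BS[\kappa]$ is a non-zero sum of copies of $\mathcal C(K'_2,E)$. Now count as in the proof of the Main Theorem.
\end{proof}

\subsection{What remains open}
Under (GC1) one expects every $v$-ordinary form to be uniserial, that is, $d^{\mathrm{sp}}(r)=0$. For $n=2$ this is Greenberg's conjecture, and our method does not reach it. We detect splitting only when it persists in a family, where it can be moved to a singular weight. We also need the level in $G'$ to vary freely, which is the role of (LC1). For $n\geq3$ the argument therefore does not rule out splitting along one of the smaller families that are ordinary at every place above $p$.

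\end{document}
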